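\documentclass{amsart}

\usepackage{amsmath, amssymb}

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Mab}{\mathrm{Mab}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The failure of K-semistable reduction]{The failure of K-semistable reduction for minimal surfaces of general type}
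\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a one-parameter family of polarized surfaces of general type, all carrying constant scalar curvature K\"ahler metrics, which has no K-semistable limit after any base change, even if the limit is allowed a real polarization. The compactness predicted by the K-moduli conjecture therefore fails for general polarizations, already in dimension two. For a fixed semistable family and polarizations near the canonical class, we show that a unique K-semistable limit exists, and that its polarization can be irrational.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective surface with ample canonical bundle $K_X$, and let $L$ be an ample line bundle on $X$. Consider the condition
\begin{equation} \label{cone}
cL-K_X \ \textrm{ is ample}, \qquad \textrm{where} \quad c=\frac{2K_X\cdot L}{L^2}.
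\end{equation}
It arose in the study of the J-flow of Donaldson \cite{D1} and Chen \cite{Ch}. Assuming (\ref{cone}), Chen \cite{Ch} bounded the Mabuchi energy of $c_1(L)$ from below, Weinkove \cite{W} proved that the flow converges, and Song-Weinkove \cite{SW1} showed that the Mabuchi energy is proper. Using a degenerate J-flow, they later extended the properness to all minimal surfaces of general type \cite{SW2}. By the theorem of Chen-Cheng \cite{CC}, a K\"ahler class with proper Mabuchi energy contains a constant scalar curvature K\"ahler (cscK) metric. So (\ref{cone}) guarantees a cscK metric in $c_1(L)$, and with it the uniform K-stability of $(X,L)$ \cite{BDL}.

Two general predictions have guided the study of K-stability. The first is the Yau-Tian-Donaldson conjecture \cite{D2}, that stability characterizes the existence of cscK metrics. J. Liu \cite{Li} recently disproved its original form with a fivefold, while Trusiani \cite{Tr} proved it for uniform K-stability.

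The second prediction concerns families. Polarized cscK manifolds form moduli spaces \cite{FS, DN}, and the \emph{K-moduli conjecture}, formulated for general polarizations by Odaka \cite{O4}, asks for projective moduli spaces of K-polystable polarized varieties. In valuative form, its compactness part is the statement of \emph{K-semistable reduction}: after a base change, every family of K-semistable polarized varieties over a punctured curve can be completed by a K-semistable fiber. For $L=K_X$ the fiber is the stable limit of Koll\'ar and Shepherd-Barron \cite{KSB, K2}, which is K-stable by \cite{O1}. For Fano varieties with $L=-K_X$, the statement was proved in \cite{BHLX, LXZ}. Wang-Xu \cite{WX} showed that its analogue for asymptotic Chow stability is false. For other polarizations, Hattori \cite{H2} studied the uniqueness of the limit under a stronger stability hypothesis.

We show here that K-semistable reduction fails, and that it does so among the cscK surfaces given by (\ref{cone}). To state this precisely, let $(S,0)$ be a pointed smooth curve and let $(X_t,L_t)$, for $t\in S\setminus\{0\}$, be a smooth projective family of polarized surfaces. A \emph{limit} of the family consists of a nonconstant morphism $(S',0)\to(S,0)$ of pointed smooth curves, a flat projective morphism $\cY\to S'$ and a relatively ample $\RR$-Cartier divisor $M$ on $\cY$, such that:
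\begin{enumerate}
\item[(a)] over $S'\setminus\{0\}$, $\cY$ is the pull-back of the given family, and $M$ is $\RR$-linearly equivalent to the pull-back of $L$;
\item[(b)] $K_{\cY}$ is $\QQ$-Cartier and the fiber $Y_0$ is semi log canonical.
\end{enumerate}
We may always shrink $S$ and $S'$ around $0$. The limit is \emph{rational} if $M$ is a $\QQ$-divisor, and \emph{K-semistable} if $(Y_0,M)$ is K-semistable (the definition is recalled in Section \ref{sectionest}). Condition (b) is the usual one in moduli theory. Indeed, Odaka \cite{O2} showed that a K-semistable polarized variety which is $\QQ$-Gorenstein, $S_2$ and nodal in codimension one must be semi log canonical. The K-moduli conjecture asks for a rational limit, but we can rule out real limits as well.

\begin{theorem} \label{maintheorem}
There exists a smooth projective family of polarized surfaces $(X_t,L_t)$ over a punctured curve with the following properties.
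\begin{enumerate}
\item[(i)] For every $t$, the bundle $K_{X_t}$ is ample and (\ref{cone}) holds. In particular, $c_1(L_t)$ contains a cscK metric.
\item[(ii)] The family has no K-semistable limit, rational or not.
\end{enumerate}
\end{theorem}

Unlike the counterexample in \cite{Li}, this one is not removed by passing to uniform K-stability. The surfaces $X_t$ are uniformly K-stable, and strengthening the condition on the limit can only leave fewer candidates.

The obstruction is not a matter of irrationality either. The surfaces $X_t$ degenerate to a normal crossing surface containing a cycle of four double curves on which $cL-K$ is negative. A K-semistable limit would have to contain ruled components over these curves. Each such component forces another one over the next curve of the cycle, and the process never stops.

For a fixed degeneration and $L$ close enough to the canonical class, the situation is better. We call a projective morphism $\cX\to S$ \emph{semistable} if $\cX$ and the fibers over $S\setminus\{0\}$ are smooth, and the fiber $X_0=\sum_a X_a$ is a reduced simple normal crossing divisor.

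\begin{theorem} \label{neartheorem}
Let $\cX\to S$ be a semistable family of surfaces with $K_{\cX}$ relatively ample, and let $A$ be a line bundle on $\cX$. If $|\ve|$ is sufficiently small, then the family $(X_t,K_{X_t}+\ve A)$ has a K-semistable limit of the form
$$\Big(\cX,\ K_{\cX}+\ve A+\sum_a x_a(\ve)X_a\Big), \qquad x_a(\ve)\in\RR.$$
Up to base change and numerical equivalence of the polarization, it is the only K-semistable limit.
\end{theorem}

The numbers $x_a(\ve)$ solve quadratic equations, so even here the limit need not be rational. This gives a second and very explicit counterexample to K-semistable reduction in its original form.

\begin{corollary} \label{explicit}
There is a family of double covers $X_t$ of $\PP^1\times\PP^1$, branched along smooth curves of bidegree $(8,8)$, with the following property. For every sufficiently large integer $l$, the pull-back $L_t$ of $\cO(l-1,l+1)$ satisfies (\ref{cone}), and $(X_t,L_t)$ has no rational K-semistable limit.
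\end{corollary}

Section \ref{sectionest} analyzes an arbitrary K-semistable limit, and Proposition \ref{mainprop} there reduces it to four plane polygons. We use only two kinds of test configuration, both deformations to the normal cone in the sense of Ross-Thomas \cite{RT}. The first shows that all components of $Y_0$ have the same slope, which for rational polarizations is a theorem of Hattori \cite{H1}. The second gives an inequality along double curves, of the type found by Sz\'ekelyhidi \cite{Sz} for cusps along a divisor and by Hattori \cite{H1} for J-stability. We combine them with the identity $(cL-K_X)^2=K_X^2$, which underlies Chen's reduction \cite{Ch} of the critical equation of the J-flow to a Monge-Amp\`ere equation. In Section \ref{sectionproofs} we construct the family and deduce the results above.

Our conventions are as follows. The base curve is affine, and ampleness, nefness, numerical equivalence $\equiv$ and canonical classes are taken relative to it. Pull-backs of divisors are denoted by the same letters as the divisors. The \emph{strata} of a simple normal crossing surface are its components, its irreducible double curves and its triple points. The \emph{positive cone} of a smooth projective surface is the component of $\{\gamma^2>0\}$ containing the ample classes. We use the negativity lemma \cite[Lemma 3.39]{KM} repeatedly: if $f$ is proper and birational between normal varieties, $-G$ is $f$-nef and $f_*G\ge0$, then $G\ge0$.

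\section{Estimates for K-semistable limits} \label{sectionest}

The family in Theorem \ref{maintheorem} will be a double cover of an auxiliary semistable family of surfaces $\cZ\to S$, with central fiber $Z_0=\sum_aZ_a$. Suppose that four of the components are indexed by $i\in\ZZ/4$, and that each $D_i=Z_i\cap Z_{i+1}$ is an irreducible curve. We call these four curves \emph{special}. Put
$$m_i=-Z_i\cdot D_i,\quad m_i'=-Z_{i+1}\cdot D_i,\quad k_i^-=Z_{i-1}\cdot D_i,\quad k_i^+=Z_{i+2}\cdot D_i,$$
and $k_i=k_i^-+k_i^+$. We assume that there are $\QQ$-divisors $H$ and $R$ on $\cZ$ such that the following hold.
\begin{enumerate}
\item[(A1)] Every double curve contains a triple point, $k_i^->0$, and the dual graph of $Z_0$ remains connected when the four special edges are removed.
\item[(A2)] $H$ is ample on $Z_t$ for $t\neq0$, and $H\cdot D_i=0$. There is an ample $\QQ$-divisor $B$ with $H\cdot\Gamma\ge B\cdot\Gamma$ for every non-special irreducible curve $\Gamma\subset Z_0$.
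\item[(A3)] $H\cdot R\cdot Z_a=0$ for every $a$.
\item[(A4)] For some $\rho>0$, the numbers $r_i=-R\cdot D_i$ satisfy
\begin{equation} \label{rineq}
\rho\, m_i<r_i<\rho\,\big(\min(2m_i,m_i')-2k_i\big).
\end{equation}
\end{enumerate}
Such data are constructed in Lemma \ref{construction}. Note that (\ref{rineq}) implies $m_i'>m_i>2k_i>0$ and $r_i>0$.

By (A2), $H$ is nef, and for every fixed divisor $N$ on $\cZ$ there is a constant $C$ with
\begin{equation} \label{Hdominates}
|N\cdot\Gamma|\le C\,H\cdot\Gamma \qquad\textrm{for all non-special irreducible curves } \Gamma\subset Z_0.
\end{equation}
Since $r_i>0$, it follows that $d_0H-R-\eta B$ is nef on $Z_0$ for a small $\eta>0$ and a large integer $d_0$. Thus $d_0H-R$ is ample. By Kodaira vanishing and Castelnuovo-Mumford regularity, there is a line bundle on $\cZ$ whose product with every nef line bundle is very ample. So, after multiplying $H$, $R$ and $\rho$ by a sufficiently large and divisible integer, we may assume that $dH-R-K_{\cZ}$ is a very ample line bundle for all integers $d\ge d_0$.

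Let $\cX\to\cZ$ be the double cover branched along a general member of $|2(dH-R-K_{\cZ})|$. After shrinking $S$, the family $\cX\to S$ is semistable. The preimage $X_a$ of $Z_a$ is irreducible, and so is the preimage of $D_i$, which we also call special. The canonical class $K=K_{\cX}=dH-R$ is ample. We polarize $X_t$, for $t\ne0$, by the restriction $L_t$ of $\cL=2dH$. By (A3),
\begin{equation} \label{classes}
c=1,\qquad K=dH-R,\qquad \alpha:=c\cL-K=dH+R.
\end{equation}

By a \emph{Newton polygon} we mean a closed convex set $N\subset\RR^2_{\ge0}$ with finitely many edges, which meets both axes and satisfies $N+\RR^2_{\ge0}=N$. The aim of this section is the following.

\begin{proposition} \label{mainprop}
Suppose that $d$ is sufficiently large and that $(X_t,L_t)$ has a K-semistable limit. Then there exist real numbers $\tilde r_i$ satisfying (\ref{rineq}) and Newton polygons $N_i$, for $i\in\ZZ/4$, with the following property. Define
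$$h_i(u)=\min\{v \mid (u,v)\in N_i\},\qquad g_i(v)=\min\{u \mid (u,v)\in N_i\}.$$
Then the function
\begin{equation} \label{deltai}
\delta_i(u,v)=-\tilde r_i+m_iu+m_i'v-k_i^-g_{i-1}(u)-k_i^+h_{i+1}(v)
\end{equation}
is nonnegative at every vertex of $N_i$, and vanishes on every bounded edge of $N_i$.
\end{proposition}

The proof takes four lemmas. In the first two, $\cX\to S$ can be any semistable family of surfaces with $K=K_{\cX}$ ample, $\cL$ can be any $\RR$-divisor on $\cX$ which is ample on $X_t$ for $t\ne0$, and $\alpha=c\cL-K$.

We begin by recalling K-semistability. Let $Y$ be a semi log canonical projective surface, with normalization $Y^\nu$ and conductor $\Sigma\subset Y^\nu$. Let $M$ be an ample $\RR$-Cartier divisor on $Y$, and put $c=2K_Y\cdot M/M^2$. A \emph{flag ideal} is a $\mathbb{C}^*$-invariant ideal $\fa$ on $Y\times\PP^1$ cosupported on $Y\times\{0\}$. On the normalized blow-up of $Y^\nu\times\PP^1$ along $\fa$, write $\fa=\cO(-E)$ and $M_s=M-sE$. Define
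\begin{equation} \label{Mab}
\Mab(\fa,s)=\sum_F A(F)\,F\cdot M_s^2+K_Y\cdot M_s^2-\frac c3M_s^3.
\end{equation}
Here $F$ runs over the components of the fiber over $0\in\PP^1$, and $A(F)\ge0$ is the log discrepancy of $F$ for the pair $(Y^\nu\times\PP^1,\ \Sigma\times\PP^1+Y^\nu\times\{0\})$. We say that $(Y,M)$ is \emph{K-semistable} if $\Mab(\fa,s)\ge0$ whenever $M_s$ is ample over $\PP^1$, as it is for small $s>0$. Up to the factor $M^2$, the quantity (\ref{Mab}) is the non-Archimedean Mabuchi functional. For rational $M$ the definition is equivalent to the usual one by Donaldson-Futaki invariants; see \cite{O3, BHJ} and \cite[Section 2]{H1}.

Now let $(\cY,M)$ be a K-semistable limit of $(X_t,\cL|_{X_t})$. The constant $c$ is the same for $Y_0$ as for $X_t$. By inversion of adjunction, $\cY$ is normal and $(\cY,Y_0)$ is log canonical \cite[Chapter 2]{K2}. Since $Y_0$ is Cartier and $\cY\setminus Y_0$ is smooth, $\cY$ has canonical singularities. A further base change gives another limit with the same central fiber.

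\begin{lemma} \label{tests}
\begin{enumerate}
\item[(i)] $(K_{\cY}-\frac c2M)\cdot M\cdot Y_j=0$ for every irreducible component $Y_j$ of $Y_0$.
\item[(ii)] $(cM-K_{\cY})\cdot\Gamma\ge0$ for every curve $\Gamma\subset Y_0$ which is a log canonical center of $(\cY,Y_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $e_j=(K_{\cY}-\frac c2M)\cdot M\cdot Y_j$, so that $\sum_je_j=0$. We use flag ideals $\fa=(\fb,z)$, where $\fb\subset\cO_{Y_0}$ and $z$ is the coordinate on $\PP^1$. If $\fb$ vanishes identically on $Y_j$, then $Y_j$ contributes exactly $-2se_j$ to (\ref{Mab}). Otherwise, let $\Delta$ be the divisorial part of $\fb$ on $Y_j^\nu$. On this component $E$ maps to a set of dimension at most one and $E^2$ pushes forward to $-\Delta$. So the last two terms of (\ref{Mab}) contribute
\begin{equation} \label{secondorder}
s^2(cM-K_{\cY})\cdot\Delta+O(s^3).
\end{equation}

For (i), let $\fb$ be the ideal of the union of the components other than $Y_j$. Consider the divisors $F$ over $Y_j^\nu$. If $F$ lies over a curve, then that curve is in $\Sigma$, and at its generic point $\fb$ is the ideal of $\Sigma$. Hence $A(F)=0$. If $F$ lies over a point, then $F\cdot M_s^2=O(s^2)$. Therefore
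$$0\le\Mab(\fa,s)=-2s\sum_{l\ne j}e_l+O(s^2)=2se_j+O(s^2).$$
So every $e_j$ is nonnegative, and hence zero.

For (ii), choose a divisor $Q$ over $\cY$ with center $\Gamma$ and log discrepancy zero for $(\cY,Y_0)$. For small $\eta>0$, the pair $(\cY,(1-\eta)Y_0)$ is klt and $Q$ has log discrepancy less than one for it. By \cite[Theorem 1.2 and Corollary 1.4.3]{BCHM}, there is then a projective birational morphism $\cY'\to\cY$, with $\cY'$ normal, whose only exceptional divisor is $Q$ and for which $-Q$ is $\QQ$-Cartier and ample over $\cY$. For divisible $r$, the direct image of $\cO(-rQ)$ is an ideal with cosupport $\Gamma$ which generates $\cO(-rQ)$. Let $\fb$ be its restriction to $Y_0$.

The pull-back of $K_{\cY}+Y_0$ is $K_{\cY'}+\tilde Y_0+Q$, where $\tilde Y_0$ is the strict transform. Let $Y'$ be the normalization of $\tilde Y_0$. By adjunction \cite[Chapter 4]{K1}, we obtain a log canonical pair $(Y',\Sigma')$, crepant over $(Y_0^\nu,\Sigma)$, in which every component of $Q|_{Y'}$ has coefficient one. The normalized blow-up of $Y'\times\PP^1$ along $(\cO(-rQ|_{Y'}),z)$ dominates that of $Y_0^\nu\times\PP^1$ along $\fa$. Its exceptional divisors are weighted blow-ups at the generic points of the curves of $Q|_{Y'}\times\{0\}$, so they have log discrepancy zero. Thus the first term of (\ref{Mab}) vanishes. The divisorial part of $\fb$ on $Y_0^\nu$ pushes forward to a positive multiple of $\Gamma$, and (ii) follows from (\ref{secondorder}).
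\end{proof}

We next transfer this information to a toroidal model over $\cX$. Write $\cX_{S'}=\cX\times_SS'$, and choose an ideal on $\cX_{S'}$ whose blow-up dominates $\cY$. Its values on monomial valuations form a rational piecewise affine function on the dual complex of $X_0$. By the semistable reduction theorem \cite{KKMS}, after a further base change there is a toroidal modification $\cX'\to\cX_{S'}$ which is semistable over $S'$, and such that this function is affine on each simplex of the dual complex of $X_0'$. The ideal is then principal at the generic point of every stratum of $X_0'$. So the birational map $\cX'\dashrightarrow\cY$ is defined at these points. Since the modification is toroidal and the fibers are reduced, $K_{\cX'}$ is the pull-back of $K$.

Resolve this map by morphisms $q:\cW\to\cX'$ and $p:\cW\to\cY$, where $\cW$ is smooth, its central fiber has simple normal crossing support, and $q$ is an isomorphism wherever the map is defined. Let $X_a'\subset\cX'$ and $W_a\subset\cW$ be the strict transforms of $X_a$. We call the $X_a'$ the \emph{main components}. Put
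$$M'=q_*p^*M,\qquad \alpha'=cM'-K.$$
By the negativity lemma, $p^*M=q^*M'-F$ with $F$ effective and $q$-exceptional. By condition (a) in the definition of a limit, we can write
\begin{equation} \label{decomp}
\alpha'\equiv\alpha_x-\Phi,\qquad \alpha_x:=\alpha+\sum_ax_aX_a,
\end{equation}
where $x_a\in\RR$ and $\Phi$ is an $\RR$-divisor supported on the non-main components of $X_0'$. The divisor $\Phi+cF$ is exceptional over $\cX_{S'}$, and its negative is nef over $\cX_{S'}$. So $\Phi+cF\ge0$, and hence $\Phi\ge0$. Finally, define a class on $W_a$ by
\begin{equation} \label{beta}
\beta_a=(cM-K)|_{W_a}\equiv(\alpha_x-\Phi-cF)|_{W_a}.
\end{equation}

\begin{lemma} \label{transfer}
\begin{enumerate}
\item[(i)] $\alpha'\cdot\Gamma\ge0$ for every double curve $\Gamma$ of $X_0'$.
\item[(ii)] $p$ maps $W_a$ birationally onto a component of $Y_0$. The class $\beta_a$ lies in the positive cone, and $\beta_a^2\ge K^2\cdot X_a$.
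\end{enumerate}
\end{lemma}

\begin{proof}
As $\cY$ and $\cX'$ are canonical, we have $K_{\cW}=p^*K_{\cY}+G_1=q^*K+G_2$, where $G_1$ and $G_2$ are effective and are exceptional for $p$ and $q$ respectively. Put $G=G_2-G_1$, so that
$$p^*K_{\cY}=q^*K+G.$$
Then $-G$ is $p$-nef and $p_*G\ge0$, and hence $G\ge0$. Since also $G\le G_2$, the divisor $G$ is $q$-exceptional. In particular, neither $F$ nor $G$ contains the strict transform of a stratum of $X_0'$.

Let $\tilde\Gamma\subset\cW$ be the strict transform of $\Gamma$. Then
$$\alpha'\cdot\Gamma=\big(p^*(cM-K_{\cY})+cF+G\big)\cdot\tilde\Gamma\ge(cM-K_{\cY})\cdot p_*\tilde\Gamma.$$
The right side is zero if $p$ contracts $\tilde\Gamma$. Otherwise $p(\tilde\Gamma)$ is a log canonical center of $(\cY,Y_0)$, because $\Gamma$ is one of $(\cX',X_0')$ and $G=0$ near the generic point of $\tilde\Gamma$. So (i) follows from Lemma \ref{tests}(ii).

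The restriction of $p^*K_{\cY}=K+G$ to $W_a$ is big. So $p$ does not contract $W_a$, and the class $P=M|_{W_a}$ is nef and big. By Lemma \ref{tests}(i),
$$K\cdot P\le(K+G)\cdot P=\frac c2P^2.$$
Hence $\beta_a^2-K^2\cdot X_a=c^2P^2-2cK\cdot P\ge0$ and $\beta_a\cdot P\ge\frac c2P^2>0$, which gives (ii).
\end{proof}

By the Hodge index theorem, part (ii) implies that
\begin{equation} \label{hodge}
\gamma\cdot\beta_a\ge\sqrt{\gamma^2}\,\sqrt{K^2\cdot X_a}
\end{equation}
for every $\gamma$ in the closure of the positive cone of $W_a$, or of a blow-up of $W_a$.

For the rest of the section we return to the family (\ref{classes}). Constants $C$ depend only on $\cZ$, $H$, $R$ and $B$. In particular they are independent of $d$ and of the limit. Let $\partial_a=-X_a|_{X_a}$ denote the sum of the double curves on $X_a$. Adding a multiple of the fiber in (\ref{decomp}), we may assume that $\min_ax_a=0$.

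\begin{lemma} \label{bounds}
We have
\begin{equation} \label{apriori}
0\le x_a\le C/d \qquad\textrm{and}\qquad 0\le\Phi|_{X_a'}\le C\partial_a.
\end{equation}
If $d$ is sufficiently large, then $\alpha'$ is nef on $X_a'$ and $\alpha'^2\cdot X_a'\ge K^2\cdot X_a$.
\end{lemma}

\begin{proof}
Let $\Delta_a=(\Phi+F)|_{W_a}$, which is effective. From (\ref{classes}), (\ref{beta}) and (A3),
\begin{equation} \label{balance}
K\cdot\beta_a-K^2\cdot X_a=-2R^2\cdot X_a+\sum_{b\ne a}(x_b-x_a)\,K\cdot X_a\cdot X_b-K\cdot\Delta_a.
\end{equation}
The left side is nonnegative by (\ref{hodge}). On the right, the first term is independent of $d$, and the second term sums to zero over $a$. Summing over $a$, we obtain
\begin{equation} \label{small}
0\le K\cdot\beta_a-K^2\cdot X_a\le C,\qquad 0\le K\cdot\Delta_a\le C.
\end{equation}
So the second term on the right of (\ref{balance}) is bounded too. Multiplying it by $-x_a$ and summing gives
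$$\sum_{a<b}(x_a-x_b)^2\,K\cdot X_a\cdot X_b\le C\max_ax_a.$$
The degree of $K$ on a non-special double curve is at least $d/C$, and these curves connect the dual graph by (A1). So the left side is at least $(d/C)(\max_ax_a)^2$, and $x_a\le C/d$.

Next, let $T\in X_a$ be a triple point, and let $e$ be the exceptional curve of the blow-up of $X_a$ at $T$. We view $e$, by total transform, on a surface dominating both this blow-up and $W_a$. If $\bar\Delta_a$ is the push-forward of $\Delta_a$ to $X_a$, then
$$\ord_e\Delta_a=\mathrm{mult}_T\,\bar\Delta_a+\beta_a\cdot e.$$
Fix a very ample $B'$ on $\cZ$. Its pull-back to $X_a$ is ample and base point free, and $CK-B'$ is nef for all $d\ge d_0$. Hence
$$\mathrm{mult}_T\,\bar\Delta_a\le B'\cdot\Delta_a\le CK\cdot\Delta_a\le C.$$
Applying (\ref{hodge}) to $\gamma=K-e$ gives $(K-e)\cdot\beta_a\ge K^2\cdot X_a-1$, so that $\beta_a\cdot e\le C$ by (\ref{small}). Thus $\ord_e(\Phi|_{X_a'})\le\ord_e\Delta_a\le C$.

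The morphism $X_a'\to X_a$ is toroidal, and $-\Phi$ is nonnegative on its exceptional curves by Lemma \ref{transfer}(i). So over $T$, the divisor $\Phi|_{X_a'}$ is given by a nonnegative, concave, homogeneous function $\phi$ on $\RR^2_{\ge0}$, and we have shown that $\phi(1,1)\le C$. Such a function is increasing in each variable, so $\phi(w_1,w_2)\le C(w_1+w_2)$. Every double curve contains a triple point, and this proves (\ref{apriori}).

Let $\Gamma'\subset X_a'$ be an irreducible curve which is not a double curve. Its image $\Gamma\subset X_a$ is then a curve, and is not a double curve either. By (\ref{apriori}) and (\ref{Hdominates}),
$$\alpha'\cdot\Gamma'\ge\alpha_x\cdot\Gamma-C\partial_a\cdot\Gamma\ge(d-C)\,H\cdot\Gamma,$$
which is positive for large $d$. Together with Lemma \ref{transfer}(i), this shows that $\alpha'$ is nef on $X_a'$.

Finally, on $W_a$ the class $\alpha'-\beta_a$ is effective. So $\alpha'$ is not numerically trivial there, and $\alpha'^2\cdot X_a'\ge\alpha'\cdot\beta_a>0$. Now apply (\ref{hodge}) with $\gamma=\alpha'$.
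\end{proof}

The other components of $X_0'$ can be described by toric geometry. Let $T$ be a triple point of $X_0$ lying on $X_a$, $X_b$ and $X_l$, with local equations $z_a,z_b,z_l$. The modification $\cX'$ subdivides the cone $\RR^3_{\ge0}$, and a component $E$ of $X_0'$ corresponds to the ray through
$$w=(\ord_Ez_a,\ \ord_Ez_b,\ \ord_Ez_l).$$
The coefficients of $\Phi$ define a function $\Phi(w)$ which is linear on each cone of the subdivision and vanishes on the three axes. It is concave, because $-\Phi$ is nonnegative on the double curves of $X_0'$ which are contracted to $T$. Put
$$N_T=\{\xi\in\RR^3\mid\langle\xi,w\rangle\ge\Phi(w)\textrm{ for all }w\in\RR^3_{\ge0}\}.$$
In the same way, a double curve $D\subset X_a\cap X_b$ has a Newton polygon $N_D\subset\RR^2_{\ge 0}$, which is the projection of $N_T$ for any $T\in D$. For $\xi=(\xi_a,\xi_b)\in N_D$, define
\begin{align} \nonumber
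\nu_T(\xi)&=\min\{\xi_l\mid(\xi_a,\xi_b,\xi_l)\in N_T\},\\ \label{deltaD}
\delta_D(\xi)&=(\alpha_x-\xi_aX_a-\xi_bX_b)\cdot D-\sum_{T\in D}\nu_T(\xi).
\end{align}
Each $\nu_T$ is convex, so $\delta_D$ is concave.

\begin{lemma} \label{toric}
\begin{enumerate}
\item[(i)] $\delta_D\ge0$ at every vertex of $N_D$.
\item[(ii)] Suppose that $E$ corresponds to a ray $w$ in the interior of the cone of $D$. Let $I_w$ be the vertex or bounded edge of $N_D$ on which $\langle\cdot,w\rangle$ is minimal. Then $\alpha'^2\cdot E$ is a positive multiple of the integral of $\delta_D$ along $I_w$.
\item[(iii)] Suppose that $E$ corresponds to a ray $w$ in the interior of the cone of $T$. Then $\alpha'^2\cdot E$ is a positive multiple of the area of the face of $N_T$ on which $\langle\cdot,w\rangle$ is minimal.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex $\xi$ of $N_D$ is the linear function given by $\Phi$ on some two-dimensional cone of the subdivision. This cone corresponds to a double curve $\Gamma$ of $X_0'$ which maps isomorphically onto $D$. For $T\in D$, concavity shows that on the adjacent three-dimensional cone, $\Phi$ is the linear function $(\xi,\nu_T(\xi))$. So the divisor $\Phi-\xi_aX_a-\xi_bX_b$ equals $\nu_T(\xi)X_l$ near the point of $\Gamma$ over $T$, and is zero near all other points of $\Gamma$. Hence $\alpha'\cdot\Gamma=\delta_D(\xi)$, and (i) follows from Lemma \ref{transfer}(i).

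In (ii), the surface $E$ is a toric $\PP^1$-fibration over $D$, and $\alpha'$ is nef on its fibers. Over $T$, the moment polygon of $-\Phi|_E$ is
$$\{(\xi,\xi_l)\mid\xi\in I_w,\ \xi_l\ge\nu_T(\xi)\}.$$
Suppose first that $\alpha_x$ and $\Phi$ are rational, and let $k$ be divisible. The direct image of $\cO_E(k(\alpha_x-\Phi))$ on $D$ splits into line bundles, one for each lattice point $k\xi\in kI_w$, of degree $k\delta_D(\xi)+O(1)$. The higher direct image vanishes. Comparing the coefficients of $k^2$ in the Riemann-Roch formulas on $E$ and on $D$, we find that $\alpha'^2\cdot E$ is twice the integral of $\delta_D$ with respect to lattice length. Concavity of $\Phi$ on the given subdivision is a rational polyhedral condition, so the real case follows by continuity.

In (iii), $E$ is a toric surface contracted to $T$, and the face in question is the moment polygon of the nef class $\alpha'|_E$.
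\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
By Lemma \ref{toric} and the concavity of $\delta_D$, we have $\alpha'^2\cdot E\ge0$ for every non-main component $E$. On the general fiber, $\alpha^2=K^2$. Therefore
$$\sum_a\alpha'^2\cdot X_a'+\sum_{E\textrm{ non-main}}\alpha'^2\cdot E=\sum_aK^2\cdot X_a.$$
Lemma \ref{bounds} now forces $\alpha'^2\cdot E=0$ for every non-main $E$. This has two consequences.

First, $\delta_D$ vanishes on every bounded edge of $N_D$. Indeed, the normal of such an edge is a ray of the subdivision, and on the edge $\delta_D$ is concave, nonnegative, and has integral zero.

Second, $N_T$ has no bounded two-dimensional face. So the normal of every facet of $N_T$ lies on the boundary of $\RR^3_{\ge0}$. It follows that $N_T$ is the set of points whose three projections lie in the Newton polygons of the three double curves through $T$. Denoting these polygons by $N_{ab}$, $N_{al}$ and $N_{bl}$, we get
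\begin{equation} \label{numax}
\nu_T(\xi_a,\xi_b)=\max\big(\min\{\xi_l\mid(\xi_a,\xi_l)\in N_{al}\},\ \min\{\xi_l\mid(\xi_b,\xi_l)\in N_{bl}\}\big).
\end{equation}

The two vertices of $N_D$ on the axes are given by the coefficients of $D$ in $\Phi|_{X_a'}$ and $\Phi|_{X_b'}$. By (\ref{apriori}), all bounded edges of $N_D$ lie in $[0,C]^2$, and then $\nu_T\le C$ by (\ref{numax}). If $D$ is non-special, it follows that $\delta_D\ge dH\cdot D-C>0$ on any bounded edge. So $N_D$ has no bounded edge, and $N_D=\RR^2_{\ge0}$.

Let $N_i$ be the Newton polygon of the special curve $X_i\cap X_{i+1}$, in the coordinates $(u,v)=(\xi_i,\xi_{i+1})$. By (\ref{numax}), we have $\nu_T=g_{i-1}(u)$ at the $2k_i^-$ triple points of this curve on $X_{i-1}$, and $\nu_T=h_{i+1}(v)$ at the $2k_i^+$ triple points on $X_{i+2}$. At all its other triple points, $\nu_T=0$. Thus (\ref{deltaD}) is twice the function (\ref{deltai}), with
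$$\tilde r_i=r_i-\sum_ax_a\,Z_a\cdot D_i=r_i+O(1/d).$$
For large $d$ these numbers satisfy the strict inequalities (\ref{rineq}).
\end{proof}

\section{Proofs of the theorems and the corollary} \label{sectionproofs}

It remains to produce the auxiliary family, and to show that the polygons of Proposition \ref{mainprop} cannot exist.

\begin{lemma} \label{construction}
There exist $\cZ\to S$, $H$ and $R$ satisfying (A1)--(A4).
\end{lemma}

\begin{proof}
\emph{Step 1.} In $\PP^1\times\PP^1\times\PP^1$, choose general surfaces $V_i$, for $i\in\ZZ/4$, of tridegrees $(2,1,1)$, $(1,2,1)$, $(1,1,2)$ and $(1,1,1)$. Let $V$ be a general surface linearly equivalent to $\sum V_i$. Blowing up the four curves $V\cap V_i$ one after the other resolves the pencil spanned by $V$ and $\sum V_i$. Near the fiber $\sum V_i$ this gives a semistable family, whose central fiber consists of the strict transforms $Z_i$ of the $V_i$.

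Any two of the $Z_i$ meet in an irreducible curve, and any three have a common point. Any three of the tridegrees are linearly independent. So by the Lefschetz theorem, the three double curves on $Z_i$ are numerically independent. They are $D_i$, $D_{i-1}$ and $D_i^*:=Z_i\cap Z_{i+2}$.

Fix an ample divisor $A$ on this family. By the independence just noted, for a rational $\lambda\in(\frac14,\frac12)$ close to $\frac12$ we can find $\QQ$-divisors $\theta_i$ on $Z_i$, numerically close to $\frac12A$, with
$$\theta_i\cdot D_i=\lambda A\cdot D_i,\qquad\theta_i\cdot D_{i-1}=(1-\lambda)A\cdot D_{i-1},\qquad\theta_i\cdot D_i^*=\lambda A\cdot D_i^*.$$
We may assume that $\theta_i$ and $A-\theta_i$ are ample on $Z_i$. Fix a rational $\tau>1$ such that $A-\tau\theta_i$ is still ample and $2\lambda\tau<1$.

\emph{Step 2.} For $n$ large and divisible, choose general curves $\Gamma_i\in|n\theta_i|$ on $Z_i$. They are smooth, connected and pairwise disjoint, and they meet the double curves transversally, away from the triple points. Blow them up in the total space. Let $E_i$ be the exceptional divisors and $E=\sum E_i$. We keep the names $Z_i$, $D_i$, $D_i^*$ for the strict transforms.

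The new family is semistable, with central fiber $\sum Z_i+\sum E_i$. Each $E_i$ meets all four $Z_j$, and (A1) holds. Moreover, as $n\to\infty$,
\begin{equation} \label{asymp}
\begin{gathered}
E\cdot D_i=nA\cdot D_i,\qquad k_i=O(1),\\
m_i=\lambda nA\cdot D_i+O(1),\qquad m_i'=(1-\lambda)nA\cdot D_i+O(1).
\end{gathered}
\end{equation}

We claim that for large $n$, the divisor $H_\tau=A-\frac\tau nE$ is nonnegative on every non-special curve of the central fiber. Let $\partial$ be the sum of the three double curves on $Z_i$ before the blow-up, and let $\tilde\partial$ be its strict transform. The surface $Z_i$ has been blown up once at each point of $\Gamma_j\cap\partial$, for $j\ne i$. Hence
$$H_\tau|_{Z_i}\equiv\Big(A-\tau\theta_i-\frac\tau n\partial\Big)+\frac\tau n\tilde\partial.$$
For large $n$, the first term is the pull-back of an ample class. So $H_\tau$ is nonnegative on every curve of $Z_i$ outside $\tilde\partial$. Also $H_\tau\cdot D_i^*=(1-2\lambda\tau)A\cdot D_i^*>0$.

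The surface $E_i$ is the projectivization of the conormal bundle of $\Gamma_i$. This bundle is an extension of two line bundles, of degrees $-n\theta_i\cdot\Gamma_i$ and $-Z_i\cdot\Gamma_i$ (computed before the blow-up). Both degrees become positive after twisting by $\frac n\tau A$, if $n$ is large. So $H_\tau$ is nef on $E_i$, and the claim is proved.

Put $H_1=A-\frac1nE$. Then $H_1\cdot D_i=0$, and $H_1$ is ample on the general fiber. It is a convex combination, with positive weights, of $H_\tau$ and an ample divisor $A-\eta E$ with $\eta>0$ small. So $H_1$ satisfies (A2), with $B$ a multiple $B_1$ of $A-\eta E$.

\emph{Step 3.} After an \'etale base change, choose for each of the eight components $Z_a$ of the central fiber a section through a general point of $Z_a$. Shrink the base so that the sections are disjoint, and blow them up. Call the resulting semistable family $\cZ$, and the exceptional divisors $\cE_a$. For a small rational $\eta'>0$, the divisor $B=B_1-\eta'\sum\cE_a$ is ample, and
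$$H=H_1-\eta'\sum_a\cE_a$$
satisfies (A2). The number $H\cdot\cE_a\cdot Z_b$ equals $\eta'$ if $a=b$, and is zero otherwise. So there are rational numbers $y_a$ for which
$$R=-\frac12E+\sum_ay_a\cE_a$$
satisfies (A3). The $\cE_a$ are disjoint from the special curves, so $r_i=\frac n2A\cdot D_i$. Since $\lambda<\frac12<\min(2\lambda,1-\lambda)$, it follows from (\ref{asymp}) that (A4) holds with $\rho=1$, provided $n$ was chosen large enough.
\end{proof}

\medskip

\noindent{\it Proof of Theorem \ref{maintheorem}.} \ Take the data of Lemma \ref{construction}, and let $(X_t,L_t)$ be the family (\ref{classes}) with $d$ large. The bundle $K_{X_t}$ is ample. Since $H$ is ample on the fibers over $t\ne0$, so is $cL_t-K_{X_t}=dH+R$, after shrinking $S$. The Mabuchi energy is therefore proper \cite{SW1, SW2}, and a cscK metric exists by \cite{CC}. This proves (i).

Suppose that the family has a K-semistable limit, and let $N_i$ be the polygons of Proposition \ref{mainprop}. Put $u_i=g_i(0)$ and $v_i=h_i(0)$. Since $\delta_i(0,0)\le-\tilde r_i<0$, the origin is not a vertex of $N_i$. So $u_i,v_i>0$, and $h_i$ is a strictly decreasing bijection from $[0,u_i]$ onto $[0,v_i]$, with inverse $g_i$. The bounded edges of $N_i$ make up the graph of this bijection, and $\delta_i$ vanishes along it.

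We first show that
\begin{equation} \label{nested}
v_i<\rho<u_i\qquad\textrm{for all } i.
\end{equation}
Let $\mu$ be the largest of the eight numbers $u_i,v_i$. All the functions $g_i,h_i$ take values in $[0,\mu]$. Evaluating $\delta_i$ at $(u_i,0)$ and at $(0,v_i)$ gives
$$\tilde r_i\le m_iu_i\le\tilde r_i+k_i\mu,\qquad m_i'v_i\le\tilde r_i+k_i\mu.$$
Recall that $m_i'>m_i$. For an index $i$ at which $\mu$ is attained, (\ref{rineq}) then yields
$$(m_i-k_i)\mu\le\tilde r_i<2\rho(m_i-k_i).$$
So $\mu<2\rho$. Using (\ref{rineq}) again, for every $i$ we have
$$v_i\le\frac{\tilde r_i+2\rho k_i}{m_i'}<\rho<\frac{\tilde r_i}{m_i}\le u_i,$$
which is (\ref{nested}).

Now define a sequence by
$$\sigma_0=0,\qquad\sigma_{j+1}=h_j(\sigma_j),$$
where the indices of $h_j$, $g_j$, $u_j$, $v_j$, $\delta_j$ and $N_j$ are read modulo $4$. By (\ref{nested}) and induction, $0<\sigma_j<u_j$ for all $j\ge1$. We claim that $(\sigma_j,\sigma_{j+1})$ is a vertex of $N_j$ for all $j\ge1$.

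The function $g_0$ has a corner at $\sigma_1=v_0$, where its slope changes from a negative number to zero. Suppose that $g_{j-1}$ has a corner at $\sigma_j$. If $(\sigma_j,\sigma_{j+1})$ were not a vertex of $N_j$, it would be an interior point of a bounded edge. Along that edge $\delta_j=0$, so the sum of the two convex functions $k_j^-g_{j-1}(u)$ and $k_j^+h_{j+1}(v)$ is affine. Then each of them is affine. As $k_j^->0$, this contradicts the corner of $g_{j-1}$. So $(\sigma_j,\sigma_{j+1})$ is a vertex, and hence $g_j$ has a corner at $\sigma_{j+1}$. The claim follows by induction.

By (\ref{nested}), the map $h_3\circ h_2\circ h_1\circ h_0$ is strictly increasing on $[0,u_0]$. Since $\sigma_4>\sigma_0$, we obtain $\sigma_4<\sigma_8<\sigma_{12}<\cdots$. Thus $N_0$ has infinitely many vertices. This contradiction proves (ii). \qed

\bigskip

\noindent{\it Proof of Theorem \ref{neartheorem}.} \ Write $K=K_{\cX}$ and $\cL=K+\ve A+\sum_bx_bX_b$, and let $c=c(\ve)$ be the constant of the general fiber. We wish to solve
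\begin{equation} \label{equalslopes}
\Big(K-\frac c2\cL\Big)\cdot\cL\cdot X_a=0\qquad\textrm{for all } a.
\end{equation}
The left sides always sum to zero, and they all vanish at $\ve=0$, $x=0$. At this point their derivative in $x$ is the matrix $(-K\cdot X_a\cdot X_b)$. This is the Laplacian of a connected weighted graph, so it maps onto the hyperplane of vectors with sum zero. The implicit function theorem gives a solution $x(\ve)$ tending to zero with $\ve$. Fix this $\cL$. For small $|\ve|$, both $\cL$ and $\alpha=c\cL-K$ are ample, and (\ref{equalslopes}) says that $\alpha^2\cdot X_a=K^2\cdot X_a$.

We check that $(X_0,\cL)$ is K-semistable. The first term of (\ref{Mab}) is nonnegative. By (\ref{equalslopes}), the contribution of $X_a$ to the other two terms is a positive multiple of the non-Archimedean J-functional of $(X_a,\cL)$ with respect to $K|_{X_a}$. Hattori \cite{H1} proved that this functional is nonnegative on a rationally polarized irreducible surface whenever $K$ is pseudoeffective and $c\cL-K$ is nef. Since $\alpha$ is ample, we may approximate $\cL|_{X_a}$ and $s$ by rational data, and the inequality passes to the limit.

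For uniqueness, let $(\cY,M)$ be any K-semistable limit. We use the notation of (\ref{decomp}) and Lemma \ref{transfer} for this choice of $\cL$, and now normalize the coefficients $x_a$ in (\ref{decomp}) by $\max_ax_a=0$. Then
$$\Xi=\Phi+cF-\sum_bx_bX_b$$
is effective, and $\beta_a\equiv(\alpha-\Xi)|_{W_a}$. Suppose that $x_a=0$. Then $\Xi|_{W_a}$ is effective, and by (\ref{hodge}),
$$\alpha^2\cdot X_a\le\alpha\cdot\beta_a=\alpha^2\cdot X_a-\alpha\cdot\Xi\cdot W_a\le\alpha^2\cdot X_a.$$
Equality in the Hodge index theorem gives $\beta_a\equiv\alpha|_{W_a}$, and hence $\Xi|_{W_a}=0$. In particular $x_b=0$ whenever $X_b$ meets $X_a$. As $X_0$ is connected, these conclusions hold for every $a$.

It follows that $\sum_aM^2\cdot W_a=\sum_a\cL^2\cdot X_a=M^2\cdot Y_0$. Since $M$ is ample, the $p(W_a)$ are all the components of $Y_0$. So $\Xi$ is $p$-exceptional. But $\Xi\equiv c(\cL-M)$ is $p$-nef, and the negativity lemma gives $\Xi=0$. The ample classes $M$ and $\cL$ therefore have the same pull-back to $\cW$. Hence the morphisms from $\cW$ to the normal varieties $\cY$ and $\cX_{S'}$ contract the same curves, so $\cY=\cX_{S'}$ and $M\equiv\cL$. \qed

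\bigskip

\noindent{\it Proof of Corollary \ref{explicit}.} \ Let $\cZ$ be the blow-up of $\PP^1\times\PP^1\times\mathbb{A}^1$ along the diagonal of the fiber over $0$. Its central fiber consists of $Z_1\cong\PP^1\times\PP^1$ and the exceptional divisor $Z_2$. The line bundle $-K_{\cZ}=\cO(2,2)-Z_2$ is ample and base point free. Let $\cX$ be the double cover branched along a general member of $|-4K_{\cZ}|$. Near $0$ this is a semistable family, and $K_{\cX}$ is the pull-back of $-K_{\cZ}$.

Apply Theorem \ref{neartheorem} with $A=\cO(-2,2)$ and $\ve=1/l$. On the general fiber, $K+\ve A$ is proportional to $\cO(l-1,l+1)$. Condition (\ref{cone}) holds for large $l$, and $c=2/(1-\ve^2)$. On the component over $Z_1$, the class $K$ is the pull-back of $\cO(1,1)$, and the polarization of the limit is the pull-back of $\cO(2y-2\ve,2y+2\ve)$ for some $y>0$. Equation (\ref{equalslopes}) becomes
$$\frac{y}{y^2-\ve^2}=\frac{2}{1-\ve^2},\qquad\textrm{so that}\qquad y=\frac{l^2-1+\sqrt{l^4+14l^2+1}}{4l^2}.$$
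For $l\ge5$, the integer $l^4+14l^2+1$ lies strictly between $(l^2+6)^2$ and $(l^2+7)^2$. So $y$ is irrational, and the only K-semistable limit is not rational. \qed

\begin{remark}
The proof of Proposition \ref{mainprop} shows that a K-semistable limit would provide a nef model of $cL-K$ whose volume sits entirely on the main components. This is a solution, on a single model, of a non-Archimedean Monge-Amp\`ere equation as in \cite{BFJ}. In this sense Theorem \ref{maintheorem} is related to the failure of Zariski decompositions found by Nakayama \cite{N} and Lesieutre \cite{Le}, although the mechanism here is different. We have not studied the limiting behavior of the cscK metrics on $X_t$ as $t\to0$.
\end{remark}

\end{document}
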